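# Locally minimax estimation of multivariate convex functions with anisotropic windows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider regression on a convex body in $\mathbb R^d$ when the regression function is bounded and convex. In dimension one, a single procedure is known to attain the optimal pointwise accuracy of each individual convex function. We prove that this remains true in every dimension, with no logarithmic loss, both for estimation and for honest confidence intervals. The optimal accuracy is determined by the volume of the region on which the function is nearly affine. Our estimator is a local linear fit on a window that learns the shape of this region from the data. Its bias and variance are controlled by a Christoffel function, uniformly over arbitrarily thin windows. One evaluation costs $O(n\log n)$ operations. The same estimator is minimax in every $L^q$ norm, $q<\infty$, on every convex body. It also has a nearly parametric risk at piecewise affine functions in all dimensions.

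## 1. Introduction

**Convex regression at a point.** We want to estimate $f(x)$ from $n$ noisy values of a convex function $f$. The difficulty depends strongly on $f$: it is parametric where $f$ is affine and much greater at a vertex. Cai and Low (2015) measured it by the hardest two-point problem containing $f$. Cai, Low and Xia (2013) measured it by the shortest expected length at $f$ of a confidence interval valid for all convex functions. For $d=1$, they constructed procedures attaining these benchmarks at every $f$, up to constants. Dümbgen (2003) obtained adaptive confidence bands in the same setting.

To our knowledge, the corresponding problem has remained open for $d\ge2$. On the line, only the length of a window has to be chosen. In higher dimension, its shape and orientation must also be chosen, among polynomially many possibilities. Comparing all of them would cost a logarithm, as is usual in pointwise adaptation (Lepski, 1991).

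**Integrated risk and computation.** More is known about the squared $L^2$ risk. Han and Wellner (2016) identified the minimax exponents for bounded convex functions: $4/(d+4)$ on polytopes and $2/(d+1)$ on smooth bodies. Balázs, György and Szepesvári (2015) treated Lipschitz functions through max-affine fits. For $d\ge5$, least squares is suboptimal on polytopes, and it does not reach the parametric rate at piecewise affine functions (Kur, Gao, Guntuboyina and Sen, 2024).

Kur and Putterman (2022) gave polynomial-time estimators with the optimal exponent for Lipschitz functions and for bounded functions on polytopes. Their bounds contain logarithmic factors, and their running time is $n^{O(d)}$. In multivariate isotonic regression, a local estimator is known to improve on least squares (Deng and Zhang, 2020). We obtain a counterpart for convexity.

**Christoffel functions and unknown geometry.** Proposition 2.2 adapts a bound from the work of Bertin and Klutchnikoff (2026) on density estimation near singular boundary points. They bound the risk of a local polynomial estimator by a Christoffel function in place of the smallest eigenvalue of a Gram matrix. This bound is invariant under linear maps, so the window may be as anisotropic as the geometry requires.

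Their windows are deterministic, because the domain is known. Here the relevant set is the region on which $f$ is nearly affine, and it is unknown. We follow it through a decreasing sequence of accuracy levels. By convexity, its shape changes by a bounded factor from one level to the next. Only boundedly many windows need to be examined at each level, which removes both the logarithm and the exhaustive search.

Iterative refinement of anisotropic windows goes back to Hristache, Juditsky, Polzehl and Spokoiny (2001). Arya, da Fonseca and Mount (2017) use hierarchies of similar regions to approximate a known convex body.

**Local minimax rates and adaptation.** We define an explicit local rate $\varepsilon_f(x)$ and prove the following.

- It is a lower bound for both benchmarks above.
- One estimator and one honest interval attain it for all $f$ and $x$ simultaneously.
- On every convex body, the minimax value of $\mathsf E\int|\hat f-f|^q$ is of order $\sup_f\int\varepsilon_f^q$, and our estimator attains it.

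In particular, the rate $n^{-4/(d+4)}$ is attained without logarithms in the two settings of Kur and Putterman, at a cost of $O(n\log n)$ operations per evaluation.

**Organisation of the paper.** Section 2 presents the model, the windows and the Christoffel bound. Section 3 defines the local rate. Section 4 contains the procedure and the main results, and Section 5 derives explicit rates. The proofs are in Appendices A–D.

## 2. Framework

### 2.1. Domain, model and risk

Let $\Omega\subset\mathbb R^d$ be a known convex body of volume $|\Omega|=1$. Let $\mathcal F$ be the class of lower semicontinuous convex functions $f:\Omega\to[-1,1]$. We observe $n\ge3$ independent copies of $(X,Y)$, where
$$Y=f(X)+\xi,\qquad f\in\mathcal F,$$
and $X$ has a density $p$ on $\Omega$, which need not be known. Upper bounds use only the first of the following assumptions, and lower bounds only the second.

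- **(U)** $p\ge p_0>0$ on $\Omega$, and $\mathsf E[e^{s\xi}\mid X]\le e^{s^2/2}$ for all $s\in\mathbb R$.
- **(L)** $p\le p_1$, and $\xi$ is standard normal and independent of $X$.

Other known bounds on $f$ and on the noise reduce to (U) by rescaling $Y$. Risks are measured with a fixed exponent $q\in[1,\infty)$. Unless we say otherwise, the constants in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $d,q,p_0,p_1$. The constants $c_d,C_d$ depend only on $d$. A set $K$ is called symmetric if $K=-K$.

### 2.2. Windows

Let $Q=[-1,1]^d$. Let $\mathcal A$ be the set of matrices $DZ$, where $D$ is diagonal with entries in $\{2^k:k\in\mathbb Z\}$ and $Z$ is an upper triangular integer matrix with unit diagonal. For $R\ge1$, put
$$\mathcal N_R(A)=\{A'\in\mathcal A:\ A'Q\subset R\,AQ\ \text{ and }\ AQ\subset R\,A'Q\}.$$

**Lemma 2.1 (A locally finite family of shapes).** *Set $\rho=d(d+1)2^{d-1}$.*

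*(a) For every symmetric convex body $M$, some $A\in\mathcal A$ satisfies $AQ\subset M\subset\rho AQ$.*

*(b) For $A\in\mathcal A$, the set $\mathcal N_R(A)$ can be listed in a number of operations depending only on $d$ and $R$. In particular, its size is bounded in terms of $d$ and $R$.*

Fix an interior point $x$ of $\Omega$. The window associated with $A$ is $x+AQ$, and $A$ is *admissible* if this window lies in $\Omega$. Its $2^d+1$ disjoint *cells* are the images under $u\mapsto x+Au$ of
$$Q_0=[-\tfrac14,\tfrac14]^d,\qquad Q_e=\{u:\tfrac12\le e_iu_i\le1\text{ for all }i\},\quad e\in\{-1,1\}^d.$$
Each cell has volume $4^{-d}|AQ|$.

### 2.3. Local linear estimators and the Christoffel function

Suppose that every cell contains a design point. Give each cell the mass $(2^d+1)^{-1}$, divided equally among its design points. This defines a probability measure $\mu_A=\sum_i\mu_i\delta_{X_i}$. Let $\hat\ell_A$ be the affine function minimising $\sum_i\mu_i(Y_i-\ell(X_i))^2$.

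Let $k_A$ be the reproducing kernel of the affine functions in $L^2(\mu_A)$. Then
$$\hat\ell_A(y)=\sum_iw_i(y)Y_i,\qquad w_i(y)=\mu_i\,k_A(y,X_i).$$
The Christoffel function is
$$\frac1{k_A(y,y)}=\min\Big\{\int\ell^2\,\mathrm d\mu_A:\ \ell\text{ affine},\ \ell(y)=1\Big\}.$$

**Proposition 2.2 (Christoffel bound).** *Set $\kappa=2(2^d+1)^{1/2}$. If each cell contains at least $m\ge1$ design points, then, for all $y\in x+AQ$,*
$$k_A(y,y)\le\kappa^2,\qquad \sum_i|w_i(y)|\le\kappa,\qquad \sum_iw_i(y)^2\le4/m .$$

None of these bounds involves $A$. By contrast, with a scalar normalisation of the monomials, the smallest eigenvalue of the Gram matrix tends to zero as the window becomes thin.

We call $A$ *$\tau$-quiet* if three conditions hold:

- every cell contains a design point;
- the mean of the $\xi_i$ over each cell lies in $[-\tau,\tau]$;
- $|\sum_iw_i(y)\xi_i|\le\tau$ for all $y\in x+AQ$.

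**Proposition 2.3.** *Under (U), if $A$ is admissible and $0<\tau\le2$, then*
$$\mathsf P(A\text{ is not }\tau\text{-quiet})\le C_d\exp(-c_d\,p_0\,n\tau^2|AQ|).$$

## 3. Intrinsic geometry of a convex function

### 3.1. Flatness regions and the local rate

For an interior point $x$, put $N(x)=(\Omega-x)\cap(x-\Omega)$ and
$$M_f(x,\tau)=\{u\in N(x):\ f(x+u)+f(x-u)-2f(x)\le\tau\}.$$
The first set is the region of Macbeath (1952), and the second is its analogue for a function. We drop $f$ and $x$ when they are fixed.

For $\tau>0$, the set $M(\tau)$ is a symmetric convex body. The second difference is convex in $u$, vanishes at $0$ and is at most $4$. Hence
$$M(\tau)\subset M(r\tau)\subset rM(\tau)\quad(r\ge1),\qquad M(4)=N(x).\tag{3.1}$$
The function $a(\tau)=n\tau^2|M(\tau)|$ therefore satisfies
$$r^2a(\tau)\le a(r\tau)\le r^{d+2}a(\tau)\qquad(r\ge1).\tag{3.2}$$

**Definition 3.1 (Local rate).** Let $\varepsilon^\circ_f(x)$ be the unique solution of $a(\tau)=1$. Set $\varepsilon_f(x)=\min\{1,\varepsilon_f^\circ(x)\}$.

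Two consequences of the definition are
$$\varepsilon_f(x)\le t+(n|M_f(x,t)|)^{-1/2}\quad(t\ge0),\qquad \varepsilon_g(x)\le\varepsilon_f(x)+4\|g-f\|_\infty.\tag{3.3}$$

For example, suppose that $f(x+u)=c\sum_{i\le k}|u_i|^{\alpha_i}$ in some linear coordinates, with $c>0$, $\alpha_i\ge1$ and $0\le k\le d$. As $n\to\infty$, the rate $\varepsilon_f(x)$ is then of order $n^{-1/(2+\sum1/\alpha_i)}$. A single ridge $|u_1|$ gives $n^{-1/3}$ in every dimension. On cubic windows, balancing bias and variance at this ridge gives only $n^{-1/(d+2)}$.

### 3.2. Centred caps

The alternatives in our lower bounds are obtained by cutting the graph of $f$ with a hyperplane. The next statement adapts classical facts on caps (Ewald, Larman and Rogers, 1970) and centred sections (Caffarelli, 1992). We write $\|u\|_K=\inf\{r>0:u\in rK\}$.

**Proposition 3.2 (Centred caps).** *Let $f\in\mathcal F$, let $x$ be interior and let $t>0$. There is an affine function $\ell$ such that $h=\ell-f$, extended by $-\infty$ outside $\Omega$, and the convex body $K=\{h\ge0\}-x$ satisfy:*

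*(a) $h(x)=t$ and $-K\subset dK$;*

*(b) $h\le(d+1)t$ everywhere, and $h\ge t/2$ on $x+K/2$;*

*(c) $h(x+u)\le(1-\|u\|_K)t$ whenever $u\notin K$;*

*(d) $\frac12|M(x,t)|\le|K|\le(2d)^d|M(x,t)|$.*

We call $x+K$ the *cap* of height $t$ at $x$, and $x+K/2$ its *core*.

### 3.3. An integral bound

Flatness regions cannot be small at too many points. Write
$$\partial_\eta f(x)=\{s\in\mathbb R^d:\ f(y)\ge f(x)+\langle s,y-x\rangle-\eta\ \text{ for all }y\in\Omega\}.$$

**Proposition 3.3.** *Let $t>0$ and let $U$ be a Borel set of interior points. If a Borel set $P$ contains $\partial_{(d+1)t}f(x)$ for every $x\in U$, then*
$$\int_U|M_f(x,t)|^{-2}\,\mathrm dx\le C_d\,t^{-d}|P|.$$

The proof pairs each cap with a polar set of slopes. Arya, Arya, da Fonseca and Mount (2022) use such a pairing in polytope approximation.

## 4. Main results

### 4.1. Pointwise lower bound

**Theorem 4.1 (Local lower bound).** *Assume (L). Let $f\in\mathcal F$ with $\|f\|_\infty\le1/2$, and let $x$ be interior. There is $g\in\mathcal F$ with $\|g-f\|_\infty\le\varepsilon_f(x)$ such that every estimator $T$ satisfies*
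$$\max\{\mathsf E_f|T-f(x)|,\ \mathsf E_g|T-g(x)|\}\gtrsim\varepsilon_f(x).$$
*Moreover, every confidence interval with coverage at least $3/4$ under both $f$ and $g$ has expected length $\gtrsim\varepsilon_f(x)$ under $f$.*

### 4.2. Adaptive procedure

Set
$$b=\kappa+4,\qquad \Lambda=16b,\qquad R=2^{d+1}(\Lambda\rho)^d,\qquad \tau_j=2^{2-j}.$$

**Test of flatness.** An admissible $A$ is *accepted at level $\tau$* if every cell contains a design point and the mean of the residuals $Y_i-\hat\ell_A(X_i)$ over each cell is at most $(b-1)\tau$ in absolute value.

**Proposition 4.2.** *Let $A$ be admissible and $\tau$-quiet.*

*(a) If $AQ\subset M(\tau)$, then $A$ is accepted at level $\tau$.*

*(b) If $A$ is accepted at level $\tau$, then $AQ\subset\Lambda M(\tau)$ and $|\hat\ell_A(x)-f(x)|\le3b\tau$.*

**Selection.** Fix $\lambda\ge1$. Choose $A_0\in\mathcal A$ with $A_0Q\subset N(x)\subset\rho A_0Q$, and set $\theta_0=0$. For $j=1,2,\dots$, proceed as follows.

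1. If $n\tau_j^2|A_{j-1}Q|<\lambda$, stop. Otherwise level $j$ *begins*.
2. Test every admissible member of $\mathcal N_R(A_{j-1})$ at level $\tau_j$. If none is accepted, stop.
3. Let $A_j$ be an accepted matrix of largest determinant. Let $\theta_j$ be the point of $[\theta_{j-1}-3b\tau_{j-1},\ \theta_{j-1}+3b\tau_{j-1}]$ closest to $\hat\ell_{A_j}(x)$. Level $j$ is now *completed*.

All choices are made by fixed measurable rules. Let $J\ge0$ be the last completed level, and define
$$\hat f_\lambda(x)=\theta_J,\qquad \hat I_\lambda(x)=[\theta_J-3b\tau_J,\ \theta_J+3b\tau_J],\qquad \hat f=\hat f_1 .$$

The estimator $\hat f$ uses no information about $p$. Since $|A_{j-1}Q|\le1$, at most $2+\frac12\log_2n$ levels begin. Once $A_0$ is given, Lemma 2.1(b) shows that one evaluation takes at most $C_d\,n\log n$ arithmetic operations and $C_d\log n$ tests of membership in $\Omega$. The matrix $A_0$ depends only on $\Omega$ and $x$.

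### 4.3. Adaptive upper bounds

**Theorem 4.3 (Adaptation to every convex function).** *Assume (U). For every $f\in\mathcal F$ and every interior point $x$,*
$$\mathsf E_f|\hat f(x)-f(x)|^q\lesssim\varepsilon_f(x)^q.$$
*Let $0<\alpha\le1/4$ and $\lambda=C_d\,p_0^{-1}\log(1/\alpha)$, with $C_d$ large enough. For the same $f$ and $x$,*
$$\mathsf P_f\big(f(x)\in\hat I_\lambda(x)\big)\ge1-\alpha,\qquad \mathsf E_f|\hat I_\lambda(x)|\lesssim\sqrt{\log(1/\alpha)}\ \varepsilon_f(x).$$

Under (U) and (L), Theorems 4.1 and 4.3 show that $\hat f$ attains the benchmark of Cai and Low at every $f$ with $\|f\|_\infty\le1/2$. For fixed $\alpha$, the interval $\hat I_\lambda$ attains that of Cai, Low and Xia. By (3.3), the minimax risk over $\{g\in\mathcal F:\|g-f\|_\infty\le\varepsilon_f(x)\}$ is also of order $\varepsilon_f(x)$.

### 4.4. Integrated risk

**Theorem 4.4 (Minimax rate on every convex body).** *Assume (U) and (L). Then*
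$$\inf_T\sup_{f\in\mathcal F}\mathsf E_f\int_\Omega|T-f|^q\ \asymp\ \sup_{f\in\mathcal F}\mathsf E_f\int_\Omega|\hat f-f|^q\ \asymp\ \sup_{f\in\mathcal F}\int_\Omega\varepsilon_f^q .$$
*The constants do not depend on $\Omega$ or $n$.*

**Remark 4.5 (Scope).** The constants grow very quickly with $d$, and we do not propose the procedure for practical use in this form. It requires known bounds on $f$ and on the noise level. The function $\hat f$ need not be convex. Its $L^2$ projection onto the convex functions has no larger squared $L^2$ risk, but the operation count does not cover this projection.

## 5. Polytopes, general bodies and Lipschitz functions

Throughout this section, (U) holds and $\mathcal R(f)=\mathsf E_f\int_\Omega(\hat f-f)^2$.

**Theorem 5.1 (Explicit rates).** *Every $f\in\mathcal F$ satisfies*
$$\mathcal R(f)\lesssim\int_\Omega\min\big\{1,(n|N(x)|)^{-4/(d+4)}\big\}\,\mathrm dx.\tag{5.1}$$
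*In addition, the following bounds hold.*

*(a) If $d\ge3$, then $\mathcal R(f)\lesssim n^{-2/(d+1)}$.*

*(b) If $\Omega$ is a union of $k$ simplices with disjoint interiors, then $\mathcal R(f)\lesssim(k/n)^{4/(d+4)}$.*

*(c) If, moreover, $f$ is uniformly within $\eta$ of an affine function on each of these simplices, then $\mathcal R(f)\lesssim\eta^2+k(\log n)^d/n$.*

The orders in (a) and (b) are minimax on the ball and on a fixed polytope, respectively. This follows from Theorem 4.4, on taking $f=0$ in the first case and a positive definite quadratic in the second. Part (c) holds in every dimension.

For Lipschitz functions, the loss near a curved boundary disappears if the evaluation point is moved slightly inwards.

**Theorem 5.2 (Lipschitz functions).** *Suppose that $\Omega$ lies between the Euclidean balls of radii $r$ and $r'$ centred at $0$. Set $\delta=\frac12n^{-2/(d+4)}$ and $\tilde f(y)=\hat f((1-\delta)y)$. Every $L$-Lipschitz $f\in\mathcal F$ satisfies*
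$$\mathsf E_f\int_\Omega(\tilde f-f)^2\le Cn^{-4/(d+4)},$$
*where $C$ depends only on $d,p_0,L,r,r'$.*

This matches the minimax lower bound of Balázs, György and Szepesvári (2015).

## Appendix A. Proofs of Section *Framework*

We use two classical facts; see Schneider (2014).

- **John's theorem.** Every convex body lies between an ellipsoid and its dilate by $d$ about its centre. For a symmetric body $K$, the factor is $\sqrt d$ and the centre is $0$. In that case the polar body satisfies $c_d\le|K||K^\circ|\le C_d$.
- **Minkowski's inclusion.** A convex body $K$ with centroid $0$ satisfies $-K\subset dK$.

### A.1. Proof of Lemma 2.1

**Part (a).** Let $\|\cdot\|$ be the $\ell_\infty$ operator norm. John's theorem and an RQ factorisation give an upper triangular matrix $B$, with positive diagonal, such that $d^{-1/2}BQ\subset M\subset d^{1/2}BQ$.

Put $s=2^{1-d}d^{-1/2}$. Choose $D$ so that the diagonal of $sD^{-1}B$ lies in $[1,2)$. In each row, working from left to right, subtract integer multiples of lower rows. This gives $Z$ such that the off-diagonal entries of $G=sZ^{-1}D^{-1}B$ are at most $1$ in absolute value. Thus $\|G\|\le d+1$, and back substitution gives $\|G^{-1}\|\le2^{d-1}$.

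The matrix $A=DZ=sBG^{-1}$ satisfies $AQ\subset d^{-1/2}BQ$ and $d^{1/2}BQ\subset\rho AQ$.

**Part (b).** Let $A=DZ$ and $A'=D'Z'\in\mathcal N_R(A)$. Both $A'^{-1}A$ and its inverse have norm at most $R$. Hence the diagonal entries of $D'^{-1}D$ lie in $[1/R,R]$, which leaves boundedly many choices of $D'$.

Fix $D'$ and put $G=D'^{-1}A$. For $i<j$, the $(i,j)$ entry of $Z'^{-1}G$ equals $(Z'^{-1})_{ij}G_{jj}$ plus terms involving only earlier entries of row $i$ of $Z'^{-1}$. It is at most $R$ in absolute value, and $G_{jj}\ge1/R$. Given those earlier entries, the integer $(Z'^{-1})_{ij}$ therefore lies in an explicit interval of length at most $2R^2$. ∎

### A.2. Proof of Proposition 2.2

Write an affine function as $\ell(x+Au)=\ell_0+\langle s,u\rangle$. Its maximal modulus on the window is $|\ell_0|+\|s\|_1$. Choose $e$ so that $\ell_0$ and all the $e_is_i$ have a common sign, zeros being allowed. On the corresponding cell, $|\ell|\ge|\ell_0|+\|s\|_1/2$. Hence $\int\ell^2\,\mathrm d\mu_A\ge\kappa^{-2}\ell(y)^2$ for every $y$ in the window, which means that $k_A(y,y)\le\kappa^2$.

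The reproducing property gives $\sum_i\mu_ik_A(y,X_i)^2=k_A(y,y)$. The second bound follows by Cauchy–Schwarz. The third follows because $\mu_i\le\{(2^d+1)m\}^{-1}$. ∎

### A.3. Proof of Proposition 2.3

Each cell count is binomial with mean at least $\bar m=np_04^{-d}|AQ|$. It is smaller than $\bar m/2$ with probability at most $e^{-\bar m/8}\le e^{-\bar m\tau^2/32}$.

Condition on a design for which all counts are at least $\bar m/2$. The function $\sum_iw_i(y)\xi_i$ is affine in $y$, so it suffices to control it at the $2^d$ vertices of the window. Together with the cell means, this leaves $2^{d+1}+1$ linear forms in the noise. Each has squared coefficient norm at most $8/\bar m$, so its modulus exceeds $\tau$ with probability at most $2e^{-\bar m\tau^2/16}$. A union bound concludes. ∎

## Appendix B. Proofs of Section *Intrinsic geometry of a convex function*

### B.1. Proof of Proposition 3.2

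For $s\in\mathbb R^d$, put $h_s(y)=f(x)+t+\langle s,y-x\rangle-f(y)$ and $\Phi(s)=\int_\Omega(h_s)_+$. Since $x$ is interior, $\Phi$ tends to infinity with $s$ and has a minimiser.

The concave function $h_s$ is positive at $x$, so it vanishes at most once on each ray from $x$. Its zero set is therefore null, and $\nabla\Phi(s)=\int_{\{h_s\ge0\}}(y-x)\,\mathrm dy$. At a minimiser, $x$ is the centroid of $\{h_s\ge0\}$. Take $h=h_s$. Minkowski's inclusion proves (a).

For $u\in K$, both $x+u$ and $x-u/d$ lie in the cap, and
$$x=\tfrac1{d+1}(x+u)+\tfrac d{d+1}(x-u/d).\tag{B.1}$$
Concavity gives $h(x+u)\le(d+1)t$ and $h(x+u/2)\ge t/2$. This proves (b).

If $1\le r<\|u\|_K$, then $0>h(x+u/r)\ge(1-1/r)t+h(x+u)/r$. Letting $r\uparrow\|u\|_K$ proves (c).

Finally, the second difference of $f$ at $u$ equals $2t-h(x+u)-h(x-u)$. Thus $M(t)\subset K\cup(-K)$ and $K/d\subset M(2t)\subset2M(t)$. This proves (d). ∎

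### B.2. Two comparison lemmas

**Lemma B.1.** *If a symmetric convex body $K$ lies in a bounded convex set $L$, then $L\subset2^{d+1}(|L|/|K|)\,K$.*

*Proof.* Let $y\in L$ with $r=\|y\|_K>0$. For integers $0\le k\le r/2$, the sets $ky/r+K/2$ lie in $L$ and have disjoint interiors. Hence $|L|\ge(r/2)2^{-d}|K|$. ∎

**Lemma B.2.** *Let $x+K_x$ and $y+K_y$ be caps of $f$ of heights $t_x$ and $t_y$. If $y+K_y$ meets the core $x+K_x/2$, then*
$$x+K_x\subset y+\{1+2(d+1)^2(1+t_x/t_y)\}K_y.$$

*Proof.* The function $\psi=(d+1)t_y-h_y+h_x$ is affine on $\Omega$. By Proposition 3.2(b), it is nonnegative on $x+K_x$, and it is at most $(d+1)(t_x+t_y)$ at a point $z$ common to the two sets.

The point $z$ is the midpoint of $x$ and a point of $x+K_x$, so $\psi(x)\le2\psi(z)$. By (B.1), $\psi\le(d+1)\psi(x)$ on $x+K_x$. On this cap we thus have $h_y\ge-\psi\ge-2(d+1)^2(t_x+t_y)$. Proposition 3.2(c) concludes. ∎

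### B.3. Proof of Proposition 3.3

For a slope $s$, consider the set of positive volume
$$S(s)=\{y\in\Omega:\ f(y)-\langle s,y\rangle\le\min_\Omega(f-\langle s,\cdot\rangle)+(d+1)t\}.$$
Then $x\in S(s)$ if and only if $s\in\partial_{(d+1)t}f(x)$.

Fix $x\in U$ and take its cap of height $t$, with slope $s_0=\nabla\ell$. Let $W$ be the set of $w$ such that $|\langle w,u\rangle|\le t/2$ for all $u\in K$. Since $K\subset d\,(K\cap-K)$, the set $W$ contains $\frac t{2d}(K\cap-K)^\circ$. Hence $|W|\ge c_dt^d/|K|$.

For $w\in W$, put $\tilde h(y)=h(y)+\langle w,y-x\rangle$. Then $\tilde h(x)=t$, and $\tilde h\le(d+\frac32)t$ on the cap. Outside the cap, $\tilde h(x+u)\le(1-\|u\|_K/2)t$. Since
$$S(s_0+w)=\{\tilde h\ge\max\tilde h-(d+1)t\},$$
we obtain $x\in S(s_0+w)\subset x+(2d+2)K$. In particular, $s_0+W\subset P$. With Proposition 3.2(d), this gives
$$\int_P\frac{\mathbf 1\{x\in S(s)\}}{|S(s)|}\,\mathrm ds\ \ge\ \frac{|W|}{(2d+2)^d|K|}\ \ge\ \frac{c_d\,t^d}{|M(x,t)|^2}.$$
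Integrate over $x\in U$. By Fubini's theorem, the left-hand side integrates to at most $|P|$. ∎

## Appendix C. Proofs of Section *Main results*

### C.1. Proof of Theorem 4.1

Fix $\gamma>0$ with $(d+1)\gamma\le1/2$ and $p_1(d+1)^2(2d)^d\gamma^2\le1/4$. Take the cap of height $t=\gamma\varepsilon_f(x)$ and put $g=\max(f,\ell)=f+h_+$. Then $g\in\mathcal F$, $0\le g-f\le\varepsilon_f(x)/2$ and $g(x)-f(x)=t$.

By (3.2), $a(t)\le\gamma^2$. The Kullback–Leibler divergence between the laws of the two samples is therefore at most
$$\frac{np_1}2\int h_+^2\le\frac{p_1}2(d+1)^2(2d)^da(t)\le\frac18.\tag{C.1}$$
By Pinsker's inequality, their total variation distance is at most $1/4$.

It follows that $\mathsf P_f(|T-f(x)|\ge t/2)+\mathsf P_g(|T-g(x)|\ge t/2)\ge3/4$, which proves the first claim. An interval as in the statement contains both $f(x)$ and $g(x)$ with $\mathsf P_f$-probability at least $1/4$. Its expected length under $f$ is thus at least $t/4$. ∎

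### C.2. Proof of Proposition 4.2

**Part (a).** Let $\ell_0$ be a supporting affine function of $f$ at $x$. Since $f-\ell_0$ is nonnegative and vanishes at $x$, its value at $x+u$ is at most the second difference of $f$ at $u$. Hence $0\le f-\ell_0\le\tau$ on the window.

The fit reproduces $\ell_0$. Proposition 2.2 and quietness therefore give $|\hat\ell_A-\ell_0|\le(\kappa+1)\tau$ on the window. Each mean residual is at most $(\kappa+3)\tau=(b-1)\tau$ in absolute value.

**Part (b).** The function $g=f-\hat\ell_A$ is convex, and its mean over the design points of each cell lies in $[-b\tau,b\tau]$. Each corner cell thus contains a point where $g\le b\tau$.

If $z_e\in Q_e$ for every $e$, then $\max_e\langle s,z_e\rangle\ge\|s\|_1/2$ for all $s$, so the convex hull of the $z_e$ contains $Q/2$. Consequently, $g\le b\tau$ on $x+AQ/2$.

The central cell contains a point $z$ with $g(z)\ge-b\tau$, and $2z-x\in x+AQ/2$. Hence
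$$-3b\tau\le2g(z)-g(2z-x)\le g(x)\le b\tau.$$
This bounds the error at $x$. The second differences of $f$ and $g$ coincide, so we also obtain $AQ/2\subset M(8b\tau)\subset8bM(\tau)$. ∎

### C.3. Proof of Theorem 4.3

Fix $f$, $x$ and $\lambda\ge1$. Write $M_j=M(\tau_j)$ and $a_j=a(\tau_j)$. By (3.1) and (3.2),
$$M_j\subset M_{j-1}\subset2M_j,\qquad a_{j-1}\ge4a_j.$$
Choose $A_j^*\in\mathcal A$ with $A_j^*Q\subset M_j\subset\rho A_j^*Q$. These matrices are admissible and deterministic.

**Part (a). Good events.** For $j\ge1$, let $\mathcal E_j$ be the event that every admissible member of $\mathcal N_{R^2}(A_j^*)$ is $\tau_j$-quiet. There are at most $C_d$ such matrices, and each has $|AQ|\ge c_d|M_j|$. Proposition 2.3 gives
$$\mathsf P(\mathcal E_j^c)\le C_d\exp(-c_dp_0a_j).\tag{C.2}$$
Let $j^\circ$ be the first $j\ge1$ for which $\mathcal E_j$ fails, with $j^\circ=\infty$ if there is none.

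**Part (b). Tracking the flatness regions.** Consider the property
$$(\mathrm H_j)\qquad A_jQ\subset\Lambda M_j,\qquad|A_jQ|\ge\rho^{-d}|M_j|,\qquad|\theta_j-f(x)|\le3b\tau_j.$$
It holds for $j=0$, because $M_0=N(x)$. Assume $(\mathrm H_{j-1})$.

*Step (i). The ideal window is a candidate.* Lemma B.1, with $K=A_{j-1}Q$ and $L=\Lambda M_{j-1}$, gives $M_{j-1}\subset R\,A_{j-1}Q$. Hence $A_j^*Q\subset R\,A_{j-1}Q$. Conversely,
$$A_{j-1}Q\subset2\Lambda M_j\subset2\Lambda\rho A_j^*Q\subset R\,A_j^*Q.$$
Thus $A_j^*\in\mathcal N_R(A_{j-1})\subset\mathcal N_{R^2}(A_j^*)$.

*Step (ii). The stopping rule.* We have $\rho^{-d}|M_j|\le|A_{j-1}Q|\le(2\Lambda)^d|M_j|$. Therefore
$$\text{level }j\text{ begins if }a_j\ge\rho^d\lambda,\quad\text{and only if }a_j\ge(2\Lambda)^{-d}\lambda.\tag{C.3}$$

*Step (iii). Induction.* Suppose that level $j$ begins and that $\mathcal E_j$ holds. By Step (i), all tested matrices are $\tau_j$-quiet. By Proposition 4.2(a), $A_j^*$ is accepted. The level is therefore completed, and $|A_jQ|\ge|A_j^*Q|\ge\rho^{-d}|M_j|$.

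Proposition 4.2(b) gives $A_jQ\subset\Lambda M_j$ and $|\hat\ell_{A_j}(x)-f(x)|\le3b\tau_j$. The interval used to define $\theta_j$ contains $f(x)$, so projecting onto it does not increase the error. This proves $(\mathrm H_j)$.

We conclude that every level $j<j^\circ$ which begins is completed and satisfies $(\mathrm H_j)$.

**Part (c). Moments.** Let $j^*$ be the largest $j\ge1$ with $a_j\ge\rho^d\lambda$, or $0$ if there is none. Put $I=\min(j^*,j^\circ-1)$. By Part (b), $J\ge I$ and $(\mathrm H_I)$ holds.

Whatever happens after level $I$, the procedure enforces $|\theta_j-\theta_{j-1}|\le3b\tau_{j-1}$. Hence
$$|\theta_J-f(x)|\le9b\tau_I,\qquad\tau_J\le\tau_I.$$
For $1\le j\le j^*$ we have $a_j\ge4^{j^*-j}$. By (C.2),
$$\mathsf E\tau_I^q\le\tau_{j^*}^q+\sum_{j=1}^{j^*}\tau_{j-1}^q\,\mathsf P(\mathcal E_j^c)\le\tau_{j^*}^q\Big(1+C_d\sum_{i\ge0}2^{q(i+1)}e^{-c_dp_04^i}\Big)\lesssim\tau_{j^*}^q.$$
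Finally, $a(\tau_{j^*}/2)<\rho^d\lambda$, so (3.2) gives $\tau_{j^*}\le2(\rho^d\lambda)^{1/2}\varepsilon_f^\circ(x)$. Also $\tau_{j^*}\le4$. Thus $\tau_{j^*}\le C_d\sqrt\lambda\,\varepsilon_f(x)$. This proves the bounds on the risk and on the expected length.

**Part (d). Coverage.** If level $j^\circ$ does not begin, then $(\mathrm H_J)$ holds and $f(x)\in\hat I_\lambda(x)$. If it begins, then (C.3) gives $a_{j^\circ}\ge y:=(2\Lambda)^{-d}\lambda$. The probability of non-coverage is therefore at most
$$\sum_{j\ge1:\ a_j\ge y}\mathsf P(\mathcal E_j^c)\le C_d\sum_{i\ge0}\exp(-c_dp_04^iy).$$
This is at most $\alpha$ for the stated choice of $\lambda$. ∎

### C.4. Proof of Theorem 4.4

The upper bound follows by integrating Theorem 4.3.

For the lower bound, note that $M_{f/2}(\tau)=M_f(2\tau)\subset2M_f(\tau)$. By (3.2), $\varepsilon_f\le2^{d/2}\varepsilon_{f/2}$. It suffices to fix $f$ with $\|f\|_\infty\le1/2$ and show that the minimax risk is $\gtrsim\int\varepsilon_f^q$.

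Let $U$ be the intersection of a compact subset of the interior of $\Omega$ with one of the sets $\{\varepsilon_f^\circ\le1\}$ and $\{\varepsilon_f^\circ>1\}$. By monotone convergence, it is enough to obtain the bound $\int_U\varepsilon_f^q$, with a constant independent of $U$.

With $\gamma$ as in Section C.1, attach to each $x\in U$ a cap $x+K_x$ of height $t_x=\gamma\varepsilon_f(x)$. Define the *priority* of $x$ as $t_x$ in the first case and as $|K_x|$ in the second, where $t_x=\gamma$ is constant.

**Part (a). Selection of caps.** Let $B>1+6(d+1)^2$ be a constant, fixed in Step (ii). Choose $x_1,x_2,\dots$ successively. At step $j$, pick a point of $U\setminus\bigcup_{i<j}(x_i+BK_i)$ whose priority is at least half the supremum over this set. We write $t_i,K_i,h_i$ for the objects attached to $x_i$. For $i<j$, we have $t_j\le2t_i$.

*Step (i). An earlier cap misses every later core.* If cap $i$ met core $j$ with $i<j$, Lemma B.2 would give $x_j\in x_i+BK_i$, which is excluded. In particular, the cores are disjoint.

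Their volumes are bounded below on $U$, because $t_x\ge\gamma n^{-1/2}$ and $M(x,t_x)\supset(t_x/4)N(x)$. The selection therefore stops, and the sets $x_i+BK_i$ cover $U$. A point first covered at step $i$ was available at that step, so it has $t_x\le2t_i$. Hence
$$\int_U\varepsilon_f^q\le(2/\gamma)^qB^d\sum_it_i^q|K_i|.\tag{C.4}$$

*Step (ii). A later cap is low on every earlier core.* We claim that $h_j\le t_i/4$ on core $i$ whenever $i<j$. This follows from Proposition 3.2(b) if $t_j\le t_i/(4d+4)$.

Suppose that $t_j>t_i/(4d+4)$. Then $|K_j|\lesssim|K_i|$. In the second case, this comes from the choice of priority. In the first, it comes from (3.2) and Proposition 3.2(d), which give
$$\gamma^{d+2}/2\le nt_x^2|K_x|\le(2d)^d\gamma^2.$$
If cap $j$ met core $i$, Lemma B.2 would give $x_i+K_i\subset x_j+C_dK_j$. Apply Lemma B.1 to $K=K_i\cap(-K_i)\supset K_i/d$ and $L=x_j-x_i+C_dK_j$. It yields $x_j\in x_i+B'K_i$, where $B'$ depends only on $d$ and $\gamma$. Taking $B\ge B'$ excludes this, so $h_j<0$ on core $i$. The claim follows.

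**Part (b). Assouad's argument.** For a binary vector $\omega$ indexed by the selected caps, put
$$g_\omega=f+\max\big(\{0\}\cup\{h_i:\omega_i=1\}\big).$$
This is the maximum of $f$ and finitely many affine functions, and it belongs to $\mathcal F$.

Let $\omega$ and $\omega'$ differ only in coordinate $i$. Then $|g_\omega-g_{\omega'}|\le(h_i)_+$ everywhere. By (C.1), the laws of the two samples are within $1/4$ in total variation.

By Part (a), on core $i$ we have $g_\omega-f\ge t_i/2$ if $\omega_i=1$, and $g_\omega-f\le t_i/4$ if $\omega_i=0$. For each $y$ in this core, the average of $\mathsf E_{g_\omega}|T(y)-g_\omega(y)|^q$ over all $\omega$ is therefore at least $\frac38(t_i/8)^q$.

Integrating over the disjoint cores bounds the minimax risk below by a constant times $\sum_it_i^q|K_i|$. Inequality (C.4) completes the proof. ∎

## Appendix D. Proofs of Section *Polytopes, general bodies and Lipschitz functions*

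### D.1. Proof of Theorem 5.1

By Theorem 4.3, it suffices to bound $\int\varepsilon_f^2$. Put $\beta=4/(d+4)$.

**Proof of (5.1).** Fix an interior point $x$, and write $v=|N(x)|$ and $U_x=x+N(x)/2$. If $y\in U_x$, then $y+N(x)/2\subset\Omega$. For $t\le1$, it follows that $\partial_{(d+1)t}f(y)\subset(2d+6)N(x)^\circ$. This set has volume at most $C_d/v$.

Proposition 3.3, inequality (3.3) and Cauchy–Schwarz give
$$\frac1{|U_x|}\int_{U_x}\varepsilon_f^2\lesssim t^2+\frac1{nv\,t^{d/2}}.$$
If $nv\ge1$, take $t=(nv)^{-2/(d+4)}$. Otherwise use $\varepsilon_f\le1$. In both cases, the average is $\lesssim\min\{1,(nv)^{-\beta}\}$.

To integrate this bound in $x$, let $x=y+w/3$ with $w\in N(y)$. For $u\in N(y)$, we have $x\pm\frac23u\in\Omega$. For $u\in N(x)$, we have
$$y\pm\tfrac34u=\tfrac34(x\pm u)+\tfrac14(y-w)\in\Omega.$$
Thus $\frac23N(y)\subset N(x)\subset\frac43N(y)$, and in particular $y\in U_x$. Consequently,
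$$\int_\Omega\frac{\mathbf 1\{y\in U_x\}}{|N(x)|}\,\mathrm dx\ge4^{-d}$$
for every interior $y$. Multiplying by $\varepsilon_f(y)^2$ and applying Fubini's theorem proves (5.1).

**Part (a).** We first recover the classical bound $|\{x:|N(x)|\le s\}|\le C_ds^{2/(d+1)}$; see Bárány and Larman (1988). After a volume-preserving affine map, $\Omega$ contains a ball of radius $c_d$ centred at $0$.

Apply Proposition 3.3 with $f=0$, $t=1$ and $U=(1-\delta)\Omega$, where $0<\delta<1$. The relevant slopes have norm at most $C_d/\delta$, so $\int_U|N(x)|^{-2}\,\mathrm dx\le C_d\delta^{-d}$. Hence
$$|\{x:|N(x)|\le s\}|\le d\delta+C_ds^2\delta^{-d}.$$
For $s<1$, take $\delta=s^{2/(d+1)}$. For $s\ge1$, the bound is trivial.

The integral in (5.1) is therefore at most $C_d\int_0^1(nz^{1/\beta})^{-2/(d+1)}\,\mathrm dz$. This is $\lesssim n^{-2/(d+1)}$, because $\beta>2/(d+1)$ for $d\ge3$.

**Part (b).** Let $\Delta$ be one of the simplices, and put $N_\Delta(x)=(\Delta-x)\cap(x-\Delta)\subset N(x)$. Split $\Delta$ into $d+1$ parts according to the largest barycentric coordinate. On each part, use the other coordinates $z_1,\dots,z_d\in[0,1]$. Changing every $z_i$ by at most $z_i/d$ keeps the point in $\Delta$. Hence
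$$|N_\Delta(x)|\ge c_d|\Delta|\,z_1\cdots z_d,\qquad\mathrm dx=d!\,|\Delta|\,\mathrm dz.\tag{D.1}$$
Since $\beta<1$, the contribution of $\Delta$ to (5.1) is $\lesssim n^{-\beta}|\Delta|^{1-\beta}$. Summing over the simplices with Hölder's inequality gives $(k/n)^\beta$.

**Part (c).** For $x$ interior to $\Delta$, we have $N_\Delta(x)\subset M_f(x,4\eta)$. By (3.3),
$$\varepsilon_f(x)^2\lesssim\eta^2+\min\{1,(n|N_\Delta(x)|)^{-1}\}.$$
The region where some $z_i<1/n$ has volume $\lesssim|\Delta|/n$. On its complement, (D.1) bounds the integral of the last term by $C_d(\log n)^d/n$. Summing over the simplices concludes. ∎

### D.2. Proof of Theorem 5.2

Every point $x$ of $U=(1-\delta)\Omega$ is the centre of a ball of radius $\delta r$ contained in $\Omega$. Hence each $s\in\partial_{(d+1)\delta}f(x)$ satisfies $\|s\|_2\le L+(d+1)/r$.

Proposition 3.3 with $t=\delta$, inequality (3.3) and Cauchy–Schwarz give
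$$\int_U\varepsilon_f^2\le C(\delta^2+n^{-1}\delta^{-d/2})\le C'n^{-4/(d+4)}.$$
Moreover, $|f(y)-f((1-\delta)y)|\le Lr'\delta$. Theorem 4.3 and the change of variables $x=(1-\delta)y$, whose Jacobian is at least $2^{-d}$, complete the proof. ∎
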